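# Planar graphs without cycles of length 4 to 7 are 3-choosable

Claude

*Autonomous unpublished manuscript*

## Abstract

Dvořák and Postle proved that planar graphs without cycles of length 4 to 8 are 3-choosable, and left open whether excluding the lengths 4 to 7 suffices. We show that it does. In fact, every planar graph without cycles of length 4, 5 or 7 is DP-3-colorable and has Alon–Tarsi number at most 3. The same holds for planar graphs without cycles of length 4 to 6 whose triangles are vertex-disjoint.

These results follow from edge bounds for arbitrary graphs that take triangles into account. We also extend the Kostochka–Yancey theorem for three colors to list coloring: every graph that is not 3-choosable has a subgraph with $n$ vertices and at least $(5n-2)/3$ edges, for some $n$. This is sharp. No proof uses a computer.

## 1. Introduction

### Definitions

A graph is *3-choosable* if it can be properly colored from any lists of size 3. We use two stronger properties.

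A *correspondence assignment* gives each edge $uv$ a bijection between the three colors at $u$ and the three colors at $v$. A coloring must not use corresponding colors at the ends of any edge. A graph is *DP-3-colorable* if it has a coloring for every correspondence assignment. Such a graph is 3-choosable [8].

We write $\mathrm{AT}(G)\le 3$ if the integer polynomial $\prod_{uv\in E(G)}(x_u-x_v)$ has a monomial with nonzero coefficient and all exponents at most 2. By the Alon–Tarsi theorem [2], this also implies that $G$ is 3-choosable.

### Previous results

Steinberg conjectured that planar graphs without 4- and 5-cycles are 3-colorable. Erdős asked for the least $k$ such that excluding the cycle lengths $4,\dots,k$ suffices. Abbott and Zhou [1] proved $k\le 11$, and Borodin, Glebov, Raspaud and Salavatipour [4] proved $k\le7$. For ordinary coloring it is even enough to exclude the lengths 4, 5 and 7 [3]. Steinberg's conjecture is false [7], so $k\in\{6,7\}$. Jin, Kang, Liu and Wang [9] proved that planar graphs without 4- and 6-cycles are $(1,0,0)$-colorable, a relaxation in which one color class may induce a matching.

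For lists, the best previous results are as follows.

* Excluding the lengths 4 and 5 does not give 3-choosability (Voigt [17]). Excluding 4 to 8 does (Dvořák and Postle [8], who introduced DP-coloring for this purpose). The case 4 to 7 is stated as open in [8].
* Planar graphs without cycles of length 4, 6 or 8 are DP-3-colorable (Jin, Kang and Zhu [10]).
* With the lengths 4 to 7 excluded, DP-3-colorability was known when no two triangles intersect; see the overview in [11].
* With the lengths $\{4,5,6\}$ or $\{4,5,7\}$ excluded, it was known when triangles are at distance at least 2 (Yin and Yu [18], Rao and Wang [15]).
* A planar graph without 4- and $\ell$-cycles, where $\ell\in\{5,6,7\}$, has $\mathrm{AT}\le3$ after deleting a matching (Lu and Zhu [13]).

For general graphs, Kostochka and Yancey [12] proved that a 4-critical graph on $n$ vertices has at least $(5n-2)/3$ edges. For list coloring the best bound was $8n/5$, with small exceptions, due to Bradshaw, Choi, Kostochka and Xu [6].

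### New results

**Theorem 1.** *Every planar graph $G$ without cycles of length 4, 5 or 7 is DP-3-colorable and satisfies $\mathrm{AT}(G)\le3$. In particular, planar graphs without cycles of length 4 to 7 are 3-choosable.*

Thus the list and DP versions of Erdős's constant also lie in $\{6,7\}$. The next theorem concerns the remaining case and the class studied in [9].

**Theorem 2.** *Let $G$ be a planar graph without 4-cycles.*

*(a) Suppose $G$ has no 5-cycle, and every cycle of length $\ell\in\{6,7,8\}$ has at most $3(\ell-6)$ edges that lie in triangles. Then $G$ is DP-3-colorable and $\mathrm{AT}(G)\le3$. In particular, this holds if $G$ has no cycles of length 4 to 6 and its triangles are vertex-disjoint.*

*(b) If $G$ has no 6-cycle and its triangles are vertex-disjoint, then $\mathrm{AT}(G)\le3$.*

*(c) If $G$ has at most three triangles, then $\mathrm{AT}(G)\le3$.*

The restrictions on 6-cycles cannot simply be dropped for graphs with disjoint triangles. Montassier, Raspaud and Wang [14] constructed a non-3-choosable planar graph with no 4-cycles, 5-cycles or intersecting triangles. Part (c) contains Thomassen's theorem [16] that planar graphs of girth at least 5 are 3-choosable.

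Both theorems follow from results that do not involve planarity. A *packing* in a graph is a set $\mathcal T$ of pairwise edge-disjoint triangles. For a vertex set $X$, let $e(X)$ and $t(X)$ be the numbers of edges and of members of $\mathcal T$ inside $X$. The *potential* of $X$ is
$$p(X)=3|X|-2e(X)+t(X).$$

**Theorem 3.** *If a graph has a packing such that $p(X)\ge3$ for every nonempty vertex set $X$, then it is DP-3-colorable.*

**Theorem 4.** *Let $\mathrm{AT}(G)>3$; for example, let $G$ be a graph that is not 3-choosable. Then $G$ has a 2-connected subgraph $H$ of minimum degree at least 3, with $n$ vertices and $m$ edges, such that*

*(i) $3m\ge5n-2$, and*

*(ii) $2m\ge3n+|\mathcal T|-1$ for every packing $\mathcal T$ in $H$.*

Both inequalities are sharp for infinitely many $n$ (Section 7). Theorems 3 and 4(ii) give independent proofs of the 3-choosability in Theorem 1.

We do not decide whether all planar graphs without cycles of length 4 to 6, or without 4- and 6-cycles, are 3-colorable. Also, the subgraph in Theorem 4 may itself be 3-choosable, so we do not determine the minimum number of edges in a list-critical graph.

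### Method

We use the potential method of Kostochka and Yancey, and the proof of Theorem 4(i) follows the outline of [12]. Reductions at a triangle with two vertices of degree 3 are familiar from [4, 8, 10, 12]. Graph polynomials over finite fields have been used for group coloring in [5].

There are three further ingredients. First, the term $t(X)$ lets us abandon planarity and the cycle conditions during the induction. Second, a submodularity argument shows that one of several DP-reductions is always available. Third, in characteristic 3 the graph polynomial permits the vertex identifications that lists do not.

Graphs in Theorems 1–4 are simple, but the proofs use multigraphs. We write $X+v$ for $X\cup\{v\}$.

## 2. The potential

Let $G$ be a loopless multigraph with vertex set $V$ and packing $\mathcal T$. Call the members of $\mathcal T$ *packed*. A set is *closed* if no packed triangle has exactly two vertices in it.

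For nonempty $R\subseteq V$, form $G/R$ by deleting the edges inside $R$ and identifying $R$ to one vertex $r$. Parallel edges are kept. The packing of $G/R$ consists of the packed triangles with at most one vertex in $R$. A subgraph inherits the packed triangles that it contains.

**Lemma 5.**

*(a) $p(X\cup Y)+p(X\cap Y)\le p(X)+p(Y)$.*

*(b) Suppose a packed triangle has exactly two vertices in $X$, and let $w$ be its third vertex. Then $p(X+w)\le p(X)$. If also $X+w=V$ and $d(w)\ge3$, then $p(V)\le p(X)-2$.*

*(c) If $R$ is closed and $Y\subseteq V\setminus R$, then $p_{G/R}(Y)=p(Y)$ and*
$$p_{G/R}(Y+r)=p(R\cup Y)-p(R)+3.$$

*(d) If $A,B,C$ are closed and $A\cap B\cap C=\emptyset$, then*
$$p(A\cup B\cup C)+p(A\cap B)+p(A\cap C)+p(B\cap C)\le p(A)+p(B)+p(C).$$

*Proof.* A *unit* is a packed triangle or an edge in no packed triangle. Then $p(X)$ is $3|X|$ minus the total cost of the units, where costs are as follows. An edge costs $0,0,2$ when it has $0,1,2$ ends in $X$. A triangle costs $0,0,2,5$ when it has $0,1,2,3$ vertices in $X$.

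Both sequences are convex, which gives (a).

In (b), adding $w$ contributes 3 and raises the cost of the triangle by 3. No cost decreases. Under the extra hypotheses, $w$ lies in another unit, whose cost rises by at least 2.

Part (c) is a direct count.

For (d), intersections of closed sets are closed, and a unit costs nothing in a closed set that does not contain it. A vertex or unit contained in $j\in\{1,2\}$ of $A,B,C$ is contained in exactly $j$ of the four sets on the left. All other units cost nothing on the right. ∎

**Lemma 6.** *If every packed triangle has at least two vertices in $S$, then*
$$p(V)\le\sum_{v\notin S}\bigl(3-d(v)\bigr)+\sum_{v\in S}\Bigl(3-\tfrac34d(v)\Bigr).$$

*Proof.* We have $p(V)=\sum_v(3-d(v))+|\mathcal T|$. Each vertex $v$ lies in at most $d(v)/2$ packed triangles, so $2|\mathcal T|\le\sum_{v\in S}d(v)/2$. ∎

## 3. The planar theorems from Theorems 3 and 4

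In a graph without 4-cycles, the set of all triangles is a packing. We use this packing throughout the section.

**Lemma 7.** *If $G$ satisfies the hypothesis of Theorem 1 or Theorem 2(a), then $p(X)\ge4$ whenever $|X|\ge2$.*

*Proof.* The hypotheses pass to subgraphs, so it suffices to prove $p(V)\ge4$ by induction on $|V|\ge2$. This is clear for $|V|\le3$, so let $|V|\ge 4$.

Suppose $G$ is the union of two proper induced subgraphs that meet in nothing, one vertex, or a triangle. Then $p(V)$ is the sum of their potentials minus $0$, $3$ or $4$, respectively, so $p(V)\ge4$. If a vertex of degree 2 lies in a triangle, deleting it leaves the potential unchanged.

We may therefore assume that $G$ is a 2-connected plane graph with no separating triangle and no vertex of degree 2 in a triangle. Faces are bounded by cycles, and each triangle bounds exactly one face. The three faces across its edges are distinct and have length at least 6. If $h$ is the number of triangles, Euler's formula gives
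$$2p(V)=12-h+\sum_{|f|\ge6}(|f|-6).$$
It suffices to show that the sum is at least $h$.

Under the hypothesis of Theorem 2(a), each face $f$ with $|f|\ge6$ has at most $3(|f|-6)$ edges in triangles. For $|f|\ge9$ this is automatic. There are $3h$ such edges in total, so the sum is at least $h$.

Under the hypothesis of Theorem 1, no 6-face shares an edge with a triangle. If the third vertex of the triangle is off the face, there is a 7-cycle. If it is on the face, the 6-cycle has a chord, and there is a 4- or 5-cycle. Thus every triangle borders three distinct faces of length at least 8.

Let $g$ be the number of faces of length at least 8, and assume $h\ge 1$. The adjacency graph between triangles and these faces is simple, planar and bipartite. Hence $3h\le2(h+g)-4$, and the sum is at least $2g>h$. ∎

**Proof of Theorems 1 and 2(a).** Single vertices have potential 3, so Lemma 7 and Theorem 3 give DP-3-colorability. If $\mathrm{AT}(G)>3$, the subgraph in Theorem 4 has potential at most 1 by (ii). This contradicts Lemma 7 applied to that subgraph.

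It remains to check the special case in 2(a). Suppose there are no cycles of length 4 to 6 and the triangles are vertex-disjoint. If two consecutive edges of a cycle lie in triangles, they lie in the same triangle. A 7-cycle has no chord, so it has at most three edges in triangles. An 8-cycle cannot have three consecutive edges in triangles, so it has at most six. ∎

**Proof of Theorem 2(b) and (c).** Suppose $\mathrm{AT}(G)>3$. Take $H$ from Theorem 4, drawn in the plane with $h$ triangular faces. By (i) and Euler's formula,
$$2\ge5n-3m=10-2h+\sum_{|f|\ge5}(|f|-5).$$
This is impossible for $h\le3$, which proves (c).

In (b), a 5-face sharing an edge with a triangle would give a 4- or 6-cycle. So triangular faces border only faces $f$ with $|f|\ge7$. The triangles are disjoint and $H$ has minimum degree at least 3, so no two consecutive edges of $f$ lie on triangular faces. Thus $f$ has at most $\lfloor|f|/2\rfloor\le\frac32(|f|-5)$ such edges. The sum is therefore at least $2h$, a contradiction. ∎

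## 4. DP-coloring: proof of Theorem 3

Consider a loopless multigraph with a packing and a *root* vertex $z$. A vertex set is *rooted* if it contains $z$, and *unrooted* otherwise. Call the multigraph *sparse* if

* $p(X)\ge2$ for every rooted $X$, and
* $p(X)\ge3$ for every nonempty unrooted $X$.

Theorem 3 is a special case of the following.

**Theorem 8.** *For every correspondence assignment of a sparse multigraph, every choice of color for the root extends to a coloring.*

*Proof.* Take the colors to be the elements of $\mathbb F_3$. Let $G$ be a counterexample with the fewest vertices. All colorings below give $z$ its prescribed color.

**Step 1: degrees.** Clearly $V\ne\{z\}$. Every vertex $v\ne z$ has degree at least 3, since otherwise a coloring of $G-v$ extends to $v$.

Also $d(z)\ge2$. Indeed, $G-z$ is sparse with any root. If $z$ has degree 1, take its neighbor as the new root and give it a permitted color. If $z$ is isolated, take any root.

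**Step 2: every rooted set $R$ with $\{z\}\ne R\ne V$ has $p(R)\ge4$.**

We first note a principle that will be used twice. Let $J$ be a rooted multigraph with a correspondence assignment, let $R$ be rooted, and let $\varphi$ be a coloring of $J[R]$. Root $J/R$ at the contracted vertex. On each edge at the new root, choose a bijection in which color 0 forbids the color that $\varphi$ forbids at the other end. Minimality then gives:

> **(C)** If $J/R$ is sparse and has fewer vertices than $G$, then $\varphi$ extends to $J$.

Suppose Step 2 fails, and take an inclusion-maximal set $R$ that violates it. By Lemma 5(b), maximality and $p(V)\ge2$, the set $R$ is closed. Since $p(R)\le3$, Lemma 5(c) shows that $G/R$ is sparse. Color $G[R]$ by minimality and apply (C). This colors $G$, a contradiction.

It follows that $G$ is simple. The ends of two parallel edges would form a set of potential at most 2, which must then be $V$. But if $|V|=2$, Step 1 gives $p(V)\le0$.

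**Step 3: a triangle with two vertices of degree 3.**

Let $S$ consist of $z$ and all vertices of degree at least 4. If every packed triangle had at least two vertices in $S$, Lemma 6 would give $p(V)\le3-\frac34d(z)<2$. So some packed triangle $xyw$ has $x,y\ne z$ and $d(x)=d(y)=3$.

Let $u$ and $v$ be the third neighbors of $x$ and $y$, respectively. Possibly $u=v$. Put $H=G-x-y$. Until the end of this proof, sets are subsets of $V(H)$ unless $x$ and $y$ are explicitly added.

If $u,v,w\in X$, then $p(X+x+y)=p(X)-3$. Hence:

> **(1)** A set containing $u,v,w$ has potential at least 5, and at least 6 if it is unrooted.

If $X$ contains $w$ and one of $u,v$, but not the other, then $X+x+y\neq V$ and $p(X+x+y)=p(X)-1$. With Step 2 and (1), this gives:

> **(2)** A rooted set containing $w$ and at least one of $u,v$ has potential at least 5.

**Step 4: two ways to constrain a coloring of $H$.**

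Let $a,b$ be distinct vertices of $H$, and let $\sigma$ be a permutation of the colors.

> **(I)** Suppose every set containing $a,b$ has potential at least 5, and at least 6 if it is unrooted. Then $H$ has a coloring $c$ with $c(b)=\sigma(c(a))$.

The hypothesis implies that $a$ and $b$ are nonadjacent. Rename the colors at $b$ so that $\sigma$ is the identity, and identify $a$ with $b$. The merged vertex is the root if either $a$ or $b$ was. Packed triangles remain triangles, and sets containing both vertices lose exactly 3 in potential. The result is sparse, so minimality applies.

> **(E)** Suppose every unrooted set containing $a,b$ has potential at least 5. Then $H$ has a coloring $c$ with $c(b)\ne\sigma(c(a))$.

Here $H+ab$ is sparse by the hypothesis and Step 2, so minimality applies again.

**Step 5: the colorings of $H$.**

Rename the colors at $x$ and $y$ so that $wx$ and $wy$ carry the identity. Let $\pi$ be the permutation for which the edge $xy$ forbids $c(y)=\pi(c(x))$.

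Given a coloring $c$ of $H$, put $\gamma=c(w)$. Let $\alpha$ be the color forbidden at $x$ by $u$, and $\beta$ the color forbidden at $y$ by $v$. These are fixed bijective functions of $c(u)$ and $c(v)$.

If $\alpha=\gamma$, we can color $y$ and then $x$. If $\beta=\gamma$, we can color them in the other order. Otherwise their only available colors are $-\alpha-\gamma$ and $-\beta-\gamma$. Since $c$ does not extend, every coloring of $H$ satisfies
$$\alpha\ne\gamma,\qquad\beta\ne\gamma,\qquad\pi(-\alpha-\gamma)=-\beta-\gamma.\tag{3}$$
Every permutation of $\mathbb F_3$ has the form $s\mapsto k\pm s$, so there are two cases.

**Case 1: $\pi(s)=k+s$.**

By (3), every coloring of $H$ has $\beta=\alpha-k$.

No coloring has $\alpha=\gamma$ or $\beta=\gamma$. By (I) and (2), there are therefore unrooted sets $A\supseteq\{u,w\}$ and $B\supseteq\{v,w\}$ with
$$p(A)\le5,\qquad p(B)\le5.$$
By (1), $v\notin A$, so $u\ne v$. No coloring has $\beta\ne\alpha-k$, so (E) gives an unrooted set $C\supseteq\{u,v\}$ with $p(C)\le4$. By Lemma 5(b), we may take $A,B,C$ closed in $H-z$. Their pairwise intersections are nonempty.

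If $A\cap B\cap C=\emptyset$, Lemma 5(d), applied in $H-z$, gives
$$p(A\cup B\cup C)\le5+5+4-9=5.$$
This contradicts (1).

Suppose instead that $A\cap B\cap C\ne\emptyset$. By (1), $p(A\cup C)\ge6$, so Lemma 5(a) gives $p(A\cap C)\le3$. Similarly $p(B\cap C)\le3$. These two sets meet, so their union $D$ has $p(D)\le3+3-3=3$. The set $D$ contains $u$ and $v$. Thus $A\cup D$ contains $u,v,w$, and
$$p(A\cup D)\le5+3-3=5.$$
This again contradicts (1).

**Case 2: $\pi(s)=k-s$.**

By (3), every coloring of $H$ satisfies
$$\gamma=\alpha+\beta+k.\tag{4}$$
Since $\beta\ne\gamma$, it also satisfies $\alpha\ne-k$.

There cannot be two unrooted sets of potential at most 4, one containing $\{u,w\}$ and the other containing $\{v,w\}$. Their union would have potential at most $4+4-3=5$, contrary to (1). Since $\pi=\pi^{-1}$, the roles of $x$ and $y$ are symmetric. So we may assume:

> **(5)** Every unrooted set containing $v,w$ has potential at least 5.

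There is a rooted set $R$ containing $u$ with $p(R)\le4$. If $u=z$, take $R=\{z\}$. If $u\ne z$ and no such set exists, then (I), applied to $z$ and $u$, gives a coloring with $\alpha=-k$, which is impossible. By Lemma 5(b), take $R$ closed in $H$. By (2), $w\notin R$.

Color $H[R]$ by minimality. This fixes $\alpha$. Equation (4) now defines a bijection between the colors at $v$ and those at $w$. Form $J$ from $H$ by adding an edge $vw$ with this bijection.

We check that $J/R$ is sparse. Its unrooted sets satisfy the required bound by (5). Let $X\supseteq R$. If $v,w\in X$, then $p_J(X)=p(X)-2\ge3$ by (1). Otherwise $p_J(X)=p(X)\ge3$, by Step 2 or because $X=\{z\}$. Also $p_J(R)=p(R)\le4$. By Lemma 5(c), every rooted set of $J/R$ has potential at least $3-4+3=2$.

By (C), the coloring of $H[R]$ extends to $J$. This is a coloring of $H$ that violates (4), a contradiction. ∎

## 5. The graph polynomial in characteristic 3

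In this section and the next, multigraphs may have loops. We use the vertices themselves as variables, and put
$$\mathcal A(V)=\mathbb F_3[V]/(v^3:v\in V),\qquad P_G=\prod_{uv\in E(G)}(u-v)\in\mathcal A(V).$$
The sign of $P_G$ is irrelevant.

Call $G$ *null* if $P_G=0$. A graph with $\mathrm{AT}(G)>3$ is null. An *obstruction* is a null multigraph with no null proper subgraph. Every null multigraph contains an obstruction.

For nonempty $R\subseteq V$, fix $r\in R$ and put $y_s=s-r$ for $s\in R\setminus\{r\}$. In characteristic 3 we have $y_s^3=s^3-r^3$. Changing variables therefore gives
$$\mathcal A(V)=\mathcal B(R)\otimes\mathcal A\bigl((V\setminus R)+r\bigr),\qquad
\mathcal B(R)=\mathbb F_3[y_s:s\in R\setminus\{r\}]/(y_s^3).\tag{6}$$
The algebra $\mathcal B(R)$ is generated by the differences of vertices of $R$, so it contains $P_{G[R]}$. Its top degree is $N=2|R|-2$, and its part of that degree is spanned by
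$$\delta_R=\prod_{s\in R\setminus\{r\}}(s-r)^2 .$$
Multiplication is a perfect pairing between the parts of degrees $i$ and $N-i$, since complementary monomials form dual bases. In particular, every nonzero homogeneous element of $\mathcal B(R)$ divides $\delta_R$.

We use two elementary facts.

> **(F1)** $\delta_RQ=0$ if and only if $Q$ becomes zero when every variable of $R$ is replaced by $r$.

This follows from (6) and $\delta_Ry_s=0$.

> **(F2)** Suppose $gQ=0$ and $Q$ involves no variable from $U$. Expand $g$ in monomials in the variables of $U$, with exponents at most 2. Then each coefficient of this expansion annihilates $Q$.

This holds because those monomials form a basis of $\mathcal A(V)$ over $\mathcal A(V\setminus U)$.

**Lemma 9.** *An obstruction with a loop consists of one vertex and one loop. Every other obstruction $G$ has the following properties.*

*(a) If $\emptyset\ne R\subsetneq V$, then $G/R$ is null. Every obstruction in $G/R$ contains the contracted vertex and at least one other vertex.*

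*(b) $G$ has minimum degree at least 3, is connected, and has no cut vertex.*

*(c) Suppose $x$ has degree 3 and distinct neighbors $a,b,c$. Then identifying $a$ and $b$ in $G-x$ gives a null multigraph.*

*(d) Suppose $G$ is simple and has a triangle $xyw$ with $d(x)=d(y)=3$. Let $u,v$ be the third neighbors of $x,y$. Then $G-x-y+uv$ is null.*

*Proof.* The statement about loops is clear.

(a) Write $P_G=P_{G[R]}Q$. By minimality $P_{G[R]}\ne0$, so it divides $\delta_R$. Thus $\delta_RQ=0$, and $G/R$ is null by (F1). A subgraph of $G/R$ avoiding the contracted vertex is a proper subgraph of $G$, so it is not null. Finally, $G/R$ has no loops, so an obstruction in it has at least two vertices.

(b) If $d(x)\le2$, the product of the factors at $x$ has degree at most 2 in $x$ and leading coefficient $\pm1$. Then $G-x$ is null by (F2), a contradiction.

If $G$ were disconnected or had a cut vertex, it would be a union of proper induced subgraphs $G_1,G_2$ with exactly one common vertex. Then $G_2\cong G/V(G_1)$ would be null by (a).

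(c) Apply (F2) to $g=(x-a)(x-b)(x-c)$. Both $a+b+c$ and $ab+bc+ca$ annihilate $P_{G-x}$. Hence so does
$$(a+b)(a+b+c)-(ab+bc+ca)=a^2+ab+b^2=(a-b)^2 .$$
Now apply (F1) with $R=\{a,b\}$.

(d) The product of the factors at $x$ and $y$ is, up to sign,
$$(x-u)(y-v)\,(x^2y-xy^2-x^2w+y^2w+xw^2-yw^2).$$
Its coefficient of $x^2y^2$ is $v-u$. Apply (F2). ∎

The next lemma replaces the step "color $R$ and identify each color class" in ordinary coloring arguments.

**Lemma 10.** *Let $G$ be null. Let $a,b$ be distinct vertices of a set $R$ such that $G[R]+ab$ is not null. Then $R$ has a partition into two or three nonempty classes, separating $a$ from $b$, for which the following multigraph $G'$ is null: delete the edges inside $R$, identify each class to a vertex, and join these vertices pairwise.*

*Proof.* Since $(a-b)P_{G[R]}\ne0$, there is a multiple $D\in\mathcal B(R)$ of $P_{G[R]}$, homogeneous of degree $N-1$, with $(a-b)D=\delta_R$.

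The linear part of $\mathcal B(R)$ consists of the forms $\sum_{s\in R}c_ss$ with $\sum c_s=0$. Multiplication by $D$ defines a linear functional on this space. So there are scalars $\lambda_s\in\mathbb F_3$ with
$$D\sum c_ss=\Bigl(\sum c_s\lambda_s\Bigr)\delta_R .$$
In particular $\lambda_a\ne\lambda_b$. Let $R_1,\dots,R_j$ be the nonempty level sets of $\lambda$, so $j\in\{2,3\}$. Choose $r_i\in R_i$.

The kernel of the functional is spanned by the differences within classes, together with $r_1+r_2+r_3$ when $j=3$. Put
$$D'=\prod_{i}\delta_{R_i}\prod_{i<i'}(r_i-r_{i'})\in\mathcal B(R).$$
Its degree is $2(|R|-j)+\binom j2=N-1$. It annihilates the differences within classes. When $j=3$, it also annihilates $r_1+r_2+r_3$, because
$$(r_1-r_2)(r_1-r_3)(r_2-r_3)(r_1+r_2+r_3)=r_1^3(r_2-r_3)+r_2^3(r_3-r_1)+r_3^3(r_1-r_2)=0 .$$
By the perfect pairing, $D'$ is a scalar multiple of $D$, and hence a multiple of $P_{G[R]}$.

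Writing $P_G=P_{G[R]}Q$, we obtain $D'Q=0$. Applying (F1) to each class in turn gives $P_{G'}=0$. ∎

## 6. Proof of Theorem 4

By Lemma 9(b), it suffices to prove (i) and (ii) for every obstruction $G$. We prove each by induction on $n=|V|$. A single loop satisfies both with equality, so assume that $G$ is loopless.

Call a set $R$ *proper* if $2\le|R|<n$.

### Proof of (ii)

Fix a packing and suppose that $p(V)\ge2$.

In any multigraph with a packing, the vertex set of an obstruction with fewer than $n$ vertices has potential at most 1. This follows from the induction hypothesis, since adding edges, together with any packed triangles they complete, cannot raise the potential.

*Every proper set has potential at least 4.* Otherwise, take an inclusion-maximal proper set $R$ with $p(R)\le3$. By Lemma 5(b), $R$ is closed. By Lemma 9(a), $G/R$ contains an obstruction on a set $Y+r$ with $Y\ne\emptyset$. Lemma 5(c) gives
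$$p(R\cup Y)\le p(R)+1-3\le1 .$$
This contradicts either $p(V)\ge2$ or the maximality of $R$.

Let $S$ be the set of vertices of degree at least 4. Since $p(V)>0$, Lemma 6 shows that some packed triangle $xyw$ has $d(x)=d(y)=3$. In particular $n\ge3$, and the bound on proper sets shows that $G$ is simple. Let $u,v$ be the third neighbors of $x,y$.

If $u=v$, then $\{x,y,w,u\}$ has potential at most 3, so it equals $V$. Then $G=K_4$ and $p(V)=1$, a contradiction.

If $u\ne v$, Lemma 9(d) gives an obstruction in $G-x-y+uv$. It must use the new edge. Its vertex set is therefore a proper set whose potential in $G$ is at most $1+2=3$, a contradiction. ∎

### Proof of (i)

Put $q(X)=5|X|-3e(X)$, and suppose that $q(V)\ge3$. Minimum degree at least 3 gives $q(V)\le n/2$, so $n\ge6$.

**Claim 1.** *Every proper set $R$ has $q(R)\ge6$. In particular, $G$ is simple.*

Otherwise, take an inclusion-maximal proper set $R$ with $q(R)\le5$. By Lemma 9(a) and induction, there is a nonempty $Y\subseteq V\setminus R$ with
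$$q(R\cup Y)\le q(R)+2-5\le2 .$$
This contradicts either $q(V)\ge3$ or the maximality of $R$.

**Claim 2.** *A proper set $R$ with $q(R)=6$ induces a triangle.*

This is immediate for $|R|\le3$, so suppose $|R|\ge4$. By Lemma 9(b), there are distinct $a,b\in R$ that each have a neighbor outside $R$.

The multigraph $G[R]+ab$ is not null. An obstruction in it would use the new edge. By induction its vertex set $X$ would have $q(X)\le5$ in $G$, contrary to Claim 1.

Take $G'$ from Lemma 10, and let $W$ be an obstruction in $G'$. Since $G'$ has fewer than $n$ vertices, $5|V(W)|-3|E(W)|\le2$.

The obstruction $W$ contains $i\in\{1,2,3\}$ of the class vertices. Let $Y$ be the set of its other vertices. All but at most $\binom i2$ edges of $W$ come from distinct edges of $G[R\cup Y]$ outside $G[R]$. Hence
$$q(R\cup Y)\le6+2-5i+3\binom i2 .$$

For $i=2$ or $3$, the right side is at most 2. This contradicts Claim 1 or $q(V)\ge3$.

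For $i=1$, it equals 3, so $R\cup Y=V$. One of $a,b$ lies in a class whose vertex is not in $W$. Its edge to $V\setminus R$ was not counted above. Therefore $q(V)\le0$, a contradiction.

**Claim 3.** *No triangle has two vertices of degree 3.*

Suppose otherwise, and use the notation of Lemma 9(d). If $u=v$, then $q(\{x,y,w,u\})\le5$. If $u\ne v$, an obstruction in $G-x-y+uv$ uses the new edge, so by induction its vertex set has $q\le5$ in $G$. Both cases contradict Claim 1.

**Claim 4.** *Every vertex of degree 3 has at most one neighbor of degree 3.*

Suppose $x$ has neighbors $a,b,c$, with $d(x)=d(a)=d(c)=3$. By Claim 3, $a$ and $b$ are nonadjacent. Identify them in $G-x$. By Lemma 9(c), the resulting loopless multigraph contains an obstruction $W$.

By the minimality of $G$, the obstruction $W$ contains the merged vertex. It avoids $c$, whose degree is now 2. Form $X$ from $V(W)$ by replacing the merged vertex with $a,b,x$. This adds two vertices and at least two edges, so
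$$q(X)\le2+10-6=6 .$$
The set $X$ is proper because $c\notin X$. By Claims 1 and 2 it induces a triangle, although $a$ and $b$ are nonadjacent. This proves Claim 4.

Finally, give each vertex a charge equal to its degree. Each vertex of degree at least 4 sends $1/6$ to each neighbor of degree 3. By Claim 4, a vertex of degree 3 ends with at least $10/3$. A vertex of degree $d\ge4$ ends with at least $5d/6\ge10/3$. Thus $2m\ge10n/3$, so $q(V)\le0$, a contradiction. ∎

## 7. Sharpness of Theorem 4

Take $k\geq 1$ disjoint triangles $T_1,\dots,T_k$. Join consecutive triangles by $k-1$ pairwise disjoint edges. Add a vertex $z$ adjacent to the $k+2$ vertices that still have degree 2. The resulting graph has $n=3k+1$ vertices and $m=5k+1$ edges.

In a proper 3-coloring, the color of $z$ would appear on each $T_i$, necessarily at an end of a joining edge. There are only $k-1$ joining edges, so the graph is not 3-colorable.

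No proper subgraph has minimum degree at least 3, so the subgraph $H$ in Theorem 4 is the whole graph. With $\mathcal T=\{T_1,\dots,T_k\}$, both (i) and (ii) hold with equality.
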